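\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\def\p{\partial}
\def\db{\bar\partial}
\def\E{\mathcal E}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{On the Ricci flow near a K\"ahler-Ricci flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The curvature of the normalized K\"ahler-Ricci flow on a Fano manifold can be unbounded. We prove that the linearization of the Riemannian Ricci flow along it nevertheless satisfies a Weyl type eigenvalue bound, uniformly in time. It follows that a nearby Ricci flow, K\"ahler or not, can move away only through a bounded number of modes, and that the singular time is H\"older continuous at every K\"ahler metric in the anti-canonical class. We also bound the Morse index and nullity of a compact shrinking K\"ahler-Ricci soliton in terms of its dimension alone. The proof replaces curvature bounds by a quantitative Lefschetz argument with random divisors.
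\end{abstract}

\section{Introduction}
Let $(M,J)$ be a Fano manifold of complex dimension $n\geq2$, and let $g(t)$, $t\in[0,\infty)$, be a solution of the normalized K\"ahler-Ricci flow
\begin{equation}\label{KRF}
\frac{\p g}{\p t}=-Ric(g)+g,\qquad \omega(0)\in 2\pi c_1(M).
\end{equation}
Perturbations of $g(t)$ among \emph{all} Riemannian metrics are governed by the Einstein operator $\Delta_Eh=\nabla^*\nabla h-2Rm(h)$ on symmetric $2$-tensors, where the sign is fixed by $Rm(g)=Ric$. Our main result is the following.

\begin{thm}\label{main}
There are constants $c,C>0$, depending only on the initial K\"ahler structure, such that the eigenvalues $\lambda_1(t)\leq\lambda_2(t)\leq\cdots$ of the Einstein operator of $g(t)$ satisfy
\begin{equation}\label{weyl}
\lambda_j(t)\geq c\,j^{1/n}-C\qquad\text{for all } j\geq1,\ t\geq0.
\end{equation}
Moreover, let $g'$ be any smooth Riemannian metric with $\|g'-g(0)\|_{C^0}\leq\epsilon$, and let $g(t)+h(t)$ be the normalized Ricci-DeTurck flow with background $g(t)$ and initial value $g'$. Then the following hold, with norms taken with respect to $g(t)$.
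\begin{enumerate}
\item[(i)] The $j$-th singular value in $L^2$ of the linearized flow from time $s$ to time $t>s$ is at most $\exp\big((C-c\,j^{1/n})(t-s)\big)$.

\item[(ii)] There is a $\kappa\geq1$, independent of $g'$, such that $h(t)$ exists and $\|h(t)\|_{C^0}\leq C\epsilon e^{\kappa t}$ as long as $\epsilon e^{\kappa t}\leq c$. For small $\epsilon$, the maximal existence time $T$ of the unnormalized Ricci flow satisfies
\[
|T(g')-T(g(0))|\leq C\epsilon^{1/\kappa}.
\]
If the K-energy is bounded below, then any $\kappa>1$ is allowed, with constants depending on $\kappa$.

\item[(iii)] For $\Lambda\geq 2C$, let $P_t$ be the projection onto the eigenspaces with eigenvalue at most $8\Lambda$. Its rank is at most $C\Lambda^n$. Suppose $\epsilon\leq\epsilon(\Lambda)$, $h$ is defined on $[0,t_1)$, and $\|P_th(t)\|_{L^2}\leq\epsilon e^{-\Lambda t}$ there. Then
\[
\|h(t)\|_{C^0}\leq C(\Lambda)\,\epsilon\, e^{-(\Lambda-C)t}\qquad\text{on }[0,t_1).
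\]
If $t_1<\infty$, the solution extends past $t_1$. If $t_1=\infty$, it has the same Gromov-Hausdorff limit as $g(t)$.
\end{enumerate}
\end{thm}

For solitons the constants are universal. If $Ric+\Hess f=g$, put $H=\Delta_E+\nabla_{\nabla f}$. On tensors that are divergence free for the measure $e^{-f}dV$, the Hessian of Perelman's $\mu$ functional is $-\frac12H$ (see \cite{SW}).

\begin{thm}\label{soliton}
On a compact shrinking K\"ahler-Ricci soliton of complex dimension $n\geq 2$, the operator $H$ has at most $C(n)(1+\Lambda)^n$ eigenvalues not exceeding $\Lambda$, for every $\Lambda\geq0$. In particular, the Morse index and the nullity of $-\mu$ on the space of Riemannian metrics modulo diffeomorphisms are at most $C(n)$.

On the regular part of a possibly singular limit soliton of \eqref{KRF}, the Friedrichs extension of $H$ has discrete spectrum and satisfies the same bound, with a constant depending on the flow.
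\end{thm}

\begin{rmk}
Nothing is assumed about the curvature of $g(t)$ or the singularities of its limit. The exponent in \eqref{weyl} is that of Weyl's law, so it is optimal. The example $g'=(1+\epsilon)g(0)$ shows that $\kappa<1$ is impossible. One cannot expect such bounds for general non-collapsed Einstein metrics; see \cite{GHP} on the instability of B\"ohm's examples.
\end{rmk}

Sun-Wang \cite{SW} showed that a K\"ahler-Ricci flow starting near a K\"ahler-Einstein metric converges modulo diffeomorphisms. Their argument rests on the fact that the Hessian of $\mu$ is non-degenerate off a finite dimensional space. Among K\"ahler metrics the global picture is now known. Every flow \eqref{KRF} converges to a K\"ahler-Ricci soliton with singularities of real codimension at least four (Chen-Wang \cite{CW}, Bamler \cite{Ba}), and the limit is unique (Chen-Sun-Wang \cite{CSW}, Han-Li \cite{HL}). Li-Tian-Zhu \cite{LTZ} found examples where the limit is singular, so that the curvature is unbounded.

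The theory of non-K\"ahler perturbations has mostly been developed near one fixed smooth soliton; see \cite{CHI}, \cite{DWW}, \cite{HM}, \cite{Kr} and \cite{Li}. The index has been estimated for Einstein four-manifolds by Gursky-Kelleher-Streets \cite{GKS}, and studied under orbifold degenerations by Yudowitz \cite{Yu}. The limits of \eqref{KRF} need not be orbifolds, and their singularities need not be isolated. The direct estimate $\lambda_1\geq-C\sup|Rm|$ allows a perturbation to grow like $\exp(C\int\sup|Rm|\,dt)$, and it puts no uniform bound on the number of growing modes. Theorem \ref{main} shows that the finite dimensionality used in \cite{SW} survives the blow-up of curvature.

We now explain the proof. By the K\"ahler identities and Perelman's estimates, \eqref{weyl} reduces to a lower bound for the eigenvalues of Hodge Laplacians on forms. The usual bounds of this kind require sectional curvature \cite{CC}, injectivity radius \cite{BMT}, or low dimension and degree \cite{HoM}, none of which is available here. We use instead that the norm of a primitive form below the middle degree is an integral against a power of $\omega$. Gromov \cite{Gr} observed that this gives a spectral gap when $\omega$ has a bounded primitive. Our $\omega$ is not exact, but it differs from the zero divisor of a random section, as in Shiffman-Zelditch \cite{SZ}, by an exact current. The partial $C^0$ estimate bounds the primitive of this current on average. Hence the Gram matrix of the low eigenforms is close, in trace norm, to an intersection matrix on a single divisor. We cut repeatedly until the forms have middle degree, where the Riemann-Roch theorem takes over.

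Section 2 collects the estimates that we need along the K\"ahler-Ricci flow. Section 3 contains the eigenvalue estimate (Lemma \ref{eigen}) and a stability lemma for the Ricci-DeTurck flow (Lemma \ref{stability}). The theorems are deduced in Section 4, which ends with a description of what remains open.

\section{Preliminaries}
We write $\|\cdot\|$ for the $L^2$ norm and $\Delta$ for the Riemannian Laplacian on functions, and we put
\[
\E(h)=\int_M|\nabla h|^2-2\langle Rm(h),h\rangle .
\]
A symmetric tensor splits as $h=h^++h^-$ into a $J$-invariant and a $J$-anti-invariant part, and $\Delta_E$ preserves this splitting. The Ricci potential $u$ is defined by
\[
Ric=g-(\Hess u)^+,\qquad \int_Me^{-u}=\Vol(M).
\]
Thus $R=2n-\Delta u$, and along \eqref{KRF} we have $\p_t\omega=i\p\db u$ and $\p_t\,dV=\frac12\Delta u\,dV$.

We call the flow \emph{$A$-bounded} if at all times
\[
|u|+|\nabla u|+|\Delta u|\leq A,\qquad \|w\|^2_{L^{2n/(n-1)}}\leq A(\|\nabla w\|^2+\|w\|^2)\quad\text{for all functions }w.
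\]
We use the following known facts.

\begin{enumerate}
\item[(F1)] Every flow \eqref{KRF} is $A$-bounded for some $A$ and has bounded diameter (Perelman, see \cite{ST}; Ye \cite{Ye}; Q. S. Zhang \cite{Zq}). If the K-energy is bounded below, then $u$, $|\nabla u|$ and $\Delta u$ tend to zero uniformly (Phong-Song-Sturm-Weinkove \cite{PSSW}).

\item[(F2)] The flow generated by a K\"ahler-Ricci soliton on a Fano manifold is $A(n)$-bounded (Guo-Phong-Song-Sturm \cite{GPSS}; see also \cite[\S2.3]{Zk}).

\item[(F3)] (Chen-Wang \cite[Theorem 1.3]{CW}.) Consider a K\"ahler-Ricci flow on the time interval $(-2,2)$, normalized so that $\omega(t)$ is the curvature of a Hermitian line bundle $L$. Suppose that the Sobolev constant, $1/\Vol$, the oscillation of the Ricci potential, and the deviation of $R$ from its mean are at most $A$. Then there are an integer $k_0$ and a constant $b>0$, depending only on $n$ and $A$, such that at time $0$ an $L^2$-orthonormal basis of $H^0(M,L^{k_0})$ satisfies $\sum|s_a|^2\geq b$.

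\item[(F4)] Fano manifolds of dimension $n$ form finitely many deformation families \cite{KMM}. So their Chern numbers are bounded in terms of $n$.
\end{enumerate}

We need (F3) at all scales, together with a gradient bound. The rescaling argument below appears in \cite{Zk}, and the gradient bound in \cite{TZ}.

\begin{lem}\label{sections}
For an $A$-bounded flow there are $k_0$ and $B$, depending only on $n$ and $A$, with the following property. Let $t\geq2$ and let $k$ be a positive multiple of $k_0$. Give $M$ the metric $kg(t)$, and give $K_M^{-k}$ a metric of curvature $k\omega(t)$. Then an $L^2$-orthonormal basis of $H^0(M,K_M^{-k})$ satisfies
\[
\rho:=\sum|s_a|^2>0,\qquad \sum|\nabla s_a|^2\leq B\rho .
\]
\end{lem}

\begin{proof}
For every integer $j\geq1$, the flow $s\mapsto jg(t+s/j)$, polarized by $K_M^{-j}$, satisfies the hypotheses of (F3) with a constant independent of $j$. So $\rho\geq c(n,A)$ for $k=jk_0$.

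Let $s$ be a holomorphic section with $\|s\|=1$, and put $\sigma=\nabla s$ and $v=|\sigma|^2$. Since $\nabla^*\nabla s=ns$, we have $\int v=n$. The curvature of the line bundle is parallel and $\sigma$ has type $(1,0)$, so the Bochner formula gives
\[
\tfrac12\Delta v\geq|\nabla\sigma|^2-\Hess u(\sigma,\bar\sigma)-C(n)v.
\]
Multiply by $v^p$, where $p\geq1$, and integrate by parts, also in the Hessian term. The bound $|\nabla u|\leq A$ persists after rescaling, so
\[
\frac p2\int v^{p-1}|\nabla v|^2+\int v^p|\nabla\sigma|^2\leq C\int \big(v^{p+1}+v^{p+\frac12}|\nabla\sigma|+p\,v^p|\nabla v|\big).
\]
Hence $\int|\nabla v^{(p+1)/2}|^2\leq Cp^2\int v^{p+1}$. The Sobolev inequality also persists, and Moser iteration gives $\sup v\leq C\|v\|\leq C(n\sup v)^{1/2}$. So $\sup v\leq C$. At each point $x$ the map $s\mapsto\nabla s(x)$ has rank at most $n$, and therefore $\sum|\nabla s_a|^2\leq nC$.
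\end{proof}

Next we compare $\E$ with Hodge energies. For K\"ahler-Einstein metrics this goes back to Koiso \cite{Ko}; see also \cite{DWW}. Let $\eta=h^+(J\cdot,\cdot)$, which is a real $(1,1)$-form. Write $h^-=\psi+\bar\psi$ with $\psi=\psi_{\bar i\bar j}\,d\bar z^i\otimes d\bar z^j$, and regard $\psi$ as a $(0,1)$-form with values in $T^{1,0}M$.

\begin{lem}\label{weitz}
For every K\"ahler metric in $2\pi c_1(M)$,
\begin{align*}
\E(h^-)&=4\big(\|\db\psi\|^2+\|\db^*\psi\|^2\big),\\
\E(h^+)&\geq\|d\eta\|^2+\|d^*\eta\|^2-\Big(2+C(n)\big(\|\nabla u\|_{C^0}^2+\|\Delta u\|_{C^0}\big)\Big)\|h^+\|^2 .
\end{align*}
\end{lem}

\begin{proof}
Integration by parts and the Ricci identity give
\begin{align*}
\|\db\psi\|^2+\|\db^*\psi\|^2&=\|\nabla^{0,1}\psi\|^2+\int\langle Ric\circ\psi,\psi\rangle-\int\langle Rm(\psi),\psi\rangle,\\
\|\nabla^{1,0}\psi\|^2&=\|\nabla^{0,1}\psi\|^2+2\int\langle Ric\circ\psi,\psi\rangle ,
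\end{align*}
where the second line uses the symmetry of $\psi$. Eliminating the Ricci term, and using $\E(h^-)=2\E(\psi)$, we obtain the first claim.

Since $J$ is parallel, the Lichnerowicz Laplacian on $h^+$ corresponds to the Hodge Laplacian on $\eta$. As $|h^+|^2=2|\eta|^2$ and $h^+\circ h^+$ is $J$-invariant, this gives
\[
\E(h^+)=2\big(\|d\eta\|^2+\|d^*\eta\|^2\big)-2\|h^+\|^2+2\int\langle\Hess u,h^+\circ h^+\rangle .
\]
The tensor $h^+\circ h^+-\frac12|\eta|^2g$ is the stress-energy tensor of the $2$-form $\eta$. Its divergence is bounded by $C(n)|\eta|(|d\eta|+|d^*\eta|)$. So the absolute value of the last integral is at most
\[
C(n)\|\nabla u\|_{C^0}\|\eta\|\big(\|d\eta\|+\|d^*\eta\|\big)+\|\Delta u\|_{C^0}\|\eta\|^2 ,
\]
and Young's inequality finishes the proof.
\end{proof}

For the non-linear statements we need a crude curvature bound. Put
\[
\Phi(t)=1+\int_0^t\big(\|u\|_{C^0}+\|\Delta u\|_{C^0}\big)\,ds.
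\]
By (F1) we have $\Phi(t)\leq1+2At$, and $\Phi(t)=o(t)$ if the K-energy is bounded below.

\begin{lem}\label{curv}
There is a $C_1>0$ such that $|Rm(g(t))|\leq K(t):=e^{C_1\Phi(t)}$.
\end{lem}

\begin{proof}
Write $\omega=\omega_0+i\p\db\varphi$ with $\varphi=\int_0^tu$, so that $|\varphi|\leq\Phi$. The parabolic Schwarz lemma gives $(\p_t-\frac12\Delta)\log\tr_\omega\omega_0\leq b\tr_\omega\omega_0$, with $b>0$ depending on $\omega_0$. Hence $Q=\log\tr_\omega\omega_0-(b+1)\varphi$ satisfies
\[
(\p_t-\tfrac12\Delta)Q\leq-\tr_\omega\omega_0+(b+1)(n-u).
\]
So $\tr_\omega\omega_0\leq C$ at a maximum point of $Q$ on $M\times[0,t]$, and it follows that $\log\tr_\omega\omega_0\leq C\Phi(t)$ everywhere. Also $|\log(\omega^n/\omega_0^n)|\leq\Phi(t)$. Thus $N^{-1}\omega_0\leq\omega\leq N\omega_0$ on $[0,t]$, with $N=e^{C\Phi(t)}$.

Sherman-Weinkove \cite{ShW} proved that such a bound on a time interval of unit length implies $|Rm|\leq C(\omega_0)N^\beta$ at the end of the interval, for a universal $\beta$. This covers $t\geq1$, and the remaining times form a compact interval.
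\end{proof}

Finally, the normalized Ricci-DeTurck flow $\tilde g=g+h$ with background $g(t)$ is
\[
\p_t\tilde g=-Ric(\tilde g)+\tilde g+\tfrac12\mathcal L_W\tilde g,\qquad W^k=\tilde g^{ij}(\tilde\Gamma_{ij}^k-\Gamma_{ij}^k).
\]
It differs from the normalized Ricci flow by diffeomorphisms. For $|h|\leq\frac12$ it has the form
\begin{equation}\label{RD}
\p_th=\tfrac12\tilde g^{ij}\nabla_i\nabla_jh+Rm(h)-\tfrac12(Ric\circ h+h\circ Ric)+h+O\big(|\nabla h|^2+|Rm||h|^2\big),
\end{equation}
with dimensional constants. On a bounded time interval, a solution with $|h|\leq\delta(n)$ satisfies interior derivative estimates and can be continued. See \cite[Appendix A]{BK} for these facts.

\section{An eigenvalue estimate and a stability lemma}
The following estimate is proved at the end of this section.

\begin{lem}\label{eigen}
For an $A$-bounded flow and $t\geq2$, we have $\lambda_1(t)\geq-C(n,A)$. Moreover, for every $\Lambda\geq0$ at most $C(n,A)(1+\Lambda)^n$ of the $\lambda_j(t)$ are $\leq\Lambda$.
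\end{lem}

The metrics $g(t)$, $t\in[0,2]$, form a compact family. So the same bounds hold for all $t\geq0$, with constants depending on the flow.

\begin{lem}\label{stability}
There are $\delta_0,C>0$, depending on the flow, with the following property. Let $0<\delta\leq\delta_0$, and let $h$ solve \eqref{RD} on $[0,t_1)$ with $K(t)\|h(t)\|_{C^0}\leq\delta$. If $t_1<\infty$, then $h$ extends past $t_1$. For some constant $\theta\in[0,\frac12]$ we have
\begin{equation}\label{energy}
\frac d{dt}\|h\|^2\leq-(1-\theta)\E(h)+\big(\|\Delta u\|_{C^0}+C\delta\big)\|h\|^2 .
\end{equation}
Moreover $\|h(t)\|_{C^0}\leq C\|h(0)\|_{C^0}$ for $t\leq1$, and
\begin{equation}\label{sup}
\|h(t)\|_{C^0}\leq CK(t)^{\frac{n+1}2}\max_{s\in[t-1,t]}\|h(s)\|\qquad\text{for }t\geq1.
\end{equation}
\end{lem}

\begin{proof}
Since $K\geq1$, the solution extends if $\delta_0\leq\delta(n)$. Put $v=|h|^2$. In $\p_tv$, the terms $h$ and $-\frac12(Ric\circ h+h\circ Ric)$ of \eqref{RD} cancel against the variation of the background metric. So
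\begin{equation}\label{pointwise}
\p_tv=\tfrac12\nabla_i(\tilde g^{ij}\nabla_jv)-|\nabla h|^2+2\langle Rm(h),h\rangle+O\big(|h||\nabla h|^2+K|h|^3\big).
\end{equation}
We have $\|\nabla h\|^2\leq\E(h)+C(n)K\|h\|^2$, and $\E(h)+C\|h\|^2\geq0$ by Lemma \ref{eigen}. The integral of the error term is therefore at most
\[
C(n)\frac\delta K\big(\E(h)+C(n)K\|h\|^2\big)\leq C(n)\delta\,\E(h)+C\delta\|h\|^2 .
\]
Integrating \eqref{pointwise} and using $\p_t\,dV=\frac12\Delta u\,dV$, we obtain \eqref{energy} with $\theta=C(n)\delta$.

For small $\delta_0$, equation \eqref{pointwise} also gives
\[
\p_tv\leq\tfrac12\nabla_i(\tilde g^{ij}\nabla_jv)+C(n)Kv.
\]
The maximum principle gives the bound for $t\leq1$. The Sobolev constant and $\p_t\log dV$ are uniformly bounded, and $K$ is non-decreasing. So for $t\geq1$ parabolic Moser iteration gives $\sup v(t)\leq CK(t)^{n+1}\int_{t-1}^t\int_Mv$, which implies \eqref{sup}.
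\end{proof}

We turn to the proof of Lemma \ref{eigen}. The next three lemmas take place in the following setting. Let $(M,\omega)$ be a compact K\"ahler manifold of dimension $n$. Let $L$ and $E$ be Hermitian holomorphic line bundles with curvatures $i\Theta(L)=\omega$ and $i\Theta(E)=m\omega$, where $m\in\mathbb R$. Let $s_0,\dots,s_r$ be holomorphic sections of $L$ such that, for some $B\geq1$,
\begin{equation}\label{B}
\rho=\sum|s_a|^2>0,\qquad\sum|\nabla s_a|^2\leq B\rho .
\end{equation}
We define \emph{slices} inductively. The manifold $M$ is a slice. If $Y$ is a slice of positive dimension and a linear combination of the $s_a$ vanishes transversally on $Y$, then its zero set in $Y$ is a slice. Slices carry the induced metrics, so \eqref{B} holds on each of them. Put
\[
\chi=\max_{Y,\,p}|\chi(Y,\Omega_Y^p\otimes E)|,
\]
where $Y$ runs over all slices, including those of dimension zero.

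On a slice $Y$ of dimension $l$, let $D=D'+\db$ be the Chern connection on $E$-valued forms, and let $\Box=DD^*+D^*D$. Let $\Delta'$ and $\Delta''$ be the Laplacians of $D'$ and $\db$. The K\"ahler identities \cite[Chapter VII]{De} give
\begin{equation}\label{BKN}
\Box=\Delta'+\Delta''=2\Delta''-m(d-l)\qquad\text{on forms of degree } d.
\end{equation}
They also give $[\Delta'',\omega\wedge]=m\,\omega\wedge=-[\Delta',\omega\wedge]$. Thus $\Box$ commutes with $\omega\wedge$, and it preserves bidegrees and the Lefschetz decomposition. In particular it has the same spectrum in degrees $d$ and $2l-d$.

\begin{lem}\label{lefschetz}
There are constants $\tau=\tau(n,B)>0$ and $C(n)$ such that, if $|m|\leq\tau$, the operator $\Box$ on $E$-valued forms on $M$ has at most $C(n)\chi$ eigenvalues $\leq\tau$.
\end{lem}

We need two preparations. Denote by $\{\alpha,\beta\}$ the scalar form obtained from $\alpha\wedge\bar\beta$ using the metric of $E$. For smooth $E$-valued $d$-forms $\alpha_1,\dots,\alpha_N$ on a slice $Y$ of dimension $l\geq d$, put
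\[
G_Y=\Big(\int_Y\{\alpha_i,\alpha_j\}\wedge\omega^{l-d}\Big)_{i,j},\qquad a_Y=\sum\|\alpha_i\|^2_{L^2(Y)},\qquad b_Y=\sum\|D\alpha_i\|^2_{L^2(Y)}.
\]
We use the same notation for the restrictions of these forms to smaller slices.

The trace norm of a matrix is $\|G\|_1=\sup_U|\sum U_{ij}G_{ij}|$, the supremum being over unitary matrices. Suppose $G_{ij}=\int\{\beta_i,\gamma_j\}\wedge\vartheta$. Applying the Cauchy-Schwarz inequality at each point gives
\begin{equation}\label{trace}
\|G\|_1\leq C(n)\int|\vartheta|\Big(\sum|\beta_i|^2\Big)^{1/2}\Big(\sum|\gamma_j|^2\Big)^{1/2}.
\end{equation}
It is essential that the constant does not depend on $N$.

\begin{lem}\label{cut}
If $l>d$, there is a slice $Z\subset Y$ of dimension $l-1$ with
\[
\|G_Y-2\pi G_Z\|_1\leq C(n)\sqrt{Ba_Yb_Y},\qquad a_Z\leq C(n)Ba_Y,\qquad b_Z\leq C(n)Bb_Y .
\]
\end{lem}

\begin{proof}
Let $s=\sum\xi_as_a$, where the $\xi_a$ are independent standard complex Gaussians. By Bertini's theorem, $s$ almost surely vanishes transversally on $Y$. Let $Z$ be its zero set in $Y$. The form $\vartheta=i\db\log|s|^2$ is integrable and $|\vartheta|\leq|\nabla s|/|s|$. The Poincar\'e-Lelong formula says that $d\vartheta=2\pi[Z]-\omega$. Therefore
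\[
(G_Y-2\pi G_Z)_{ij}=\pm\int_Y\big(\{D\alpha_i,\alpha_j\}+(-1)^d\{\alpha_i,D\alpha_j\}\big)\wedge\omega^{l-d-1}\wedge\vartheta .
\]
Fix $x\in Y$. After a unitary change of the $s_a$, we may assume that $s_a(x)=0$ for $a\geq1$. Then at $x$,
\[
\mathbb E\frac{|\nabla s|}{|s|}\leq\frac{|\nabla s_0|}{\sqrt\rho}+\mathbb E\frac1{|\xi_0|}\cdot\frac{\mathbb E|\sum_{a\geq1}\xi_a\nabla s_a|}{\sqrt\rho}\leq(1+\sqrt\pi)\sqrt B .
\]
By \eqref{trace} and Fubini's theorem, $\mathbb E\|G_Y-2\pi G_Z\|_1\leq C(n)\sqrt{Ba_Yb_Y}$.

Next, $\mathbb E\log|s|^2-\log\rho$ is constant, and $i\p\db|s_a|^2=i\{\nabla s_a,\nabla s_a\}-|s_a|^2\omega$. So
\[
2\pi\,\mathbb E[Z]=\omega+i\p\db\log\rho\leq\rho^{-1}\sum i\{\nabla s_a,\nabla s_a\}\leq B\omega .
\]
Thus $\mathbb E\int_Zw\leq C(n)B\int_Yw$ for every smooth function $w\geq0$. Restriction does not increase the pointwise norm of a form. Hence $\mathbb E\,a_Z\leq C(n)Ba_Y$ and $\mathbb E\,b_Z\leq C(n)Bb_Y$. By Markov's inequality, with positive probability all three random variables are at most four times their expectations.
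\end{proof}

\begin{lem}\label{middle}
Let $S$ be a slice of dimension $d$, and suppose that the $\alpha_i$ have type $(p,q)$ with $p+q=d$. For $\sigma>0$, let $F^{p,q}$ be the span of the $(p,q)$-eigenforms of $\Delta''$ on $S$ with eigenvalue $\leq\sigma$. Then there is a matrix $G'$ of rank at most $\dim F^{p,q}$ with
\[
\|G_S-G'\|_1\leq C(n)\sqrt{a_Sb_S/\sigma}.
\]
\end{lem}

\begin{proof}
Let $\Pi$ be the spectral projection of $\Delta''$ for $[0,\sigma]$, in all bidegrees. Let $\Gamma$ be zero on the image of $\Pi$ and the inverse of $\Delta''$ on its kernel. Then $\Gamma$ commutes with $\db$, so
\[
\alpha_i=\Pi\alpha_i+\db\beta_i+\gamma_i,\qquad\beta_i=\db^*\Gamma\alpha_i,\qquad\gamma_i=\db^*\Gamma\db\alpha_i .
\]
We have $\|\beta_i\|^2\leq\|\alpha_i\|^2/\sigma$ and $\|\gamma_i\|^2\leq\|D\alpha_i\|^2/\sigma$. The form $\{D'\beta_i,\alpha_j\}$ has type $(d+1,d-1)$, so it vanishes on $S$. By Stokes' theorem,
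\[
(G_S)_{ij}=\int_S\{\Pi\alpha_i,\alpha_j\}+(-1)^d\int_S\{\beta_i,D\alpha_j\}+\int_S\{\gamma_i,\alpha_j\}.
\]
Let $G'$ be the matrix given by the first term, and apply \eqref{trace} to the other two.
\end{proof}

\noindent\textbf{Proof of Lemma \ref{lefschetz}.}
We prove the following statement by induction on $d=0,\dots,n$. There are $\tau_d(n,B)>0$ and $C_d(n)$ such that, if $|m|\leq\tau_d$, then on every slice of dimension $\geq d$ the operator $\Box$ has at most $C_d\chi$ eigenvalues $\leq\tau_d$ on $d$-forms. This suffices, since the degrees above $n$ repeat the degrees below.

Let $\tau'=\min\{1,\tau_0,\dots,\tau_{d-1}\}$ and $\sigma=\tau'/4$. We will choose $\tau_d\leq\tau'/2n$.

\emph{Slices of dimension $d$.} Let $S$ be such a slice, and define $F^{p,q}$ as in Lemma \ref{middle}, now for all $p$ and $q$. By \eqref{BKN} we have $\Box\leq2\sigma+n|m|\leq\tau'$ on $F^{p,q}$. If $p+q\neq d$, then one of $p+q$ and $2d-p-q$ is less than $d$. So the induction hypothesis gives $\dim F^{p,q}\leq C(n)\chi$ in this case. For fixed $p$, the complex $(F^{p,\bullet},\db)$ computes Dolbeault cohomology, and hence
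\[
\sum_q(-1)^q\dim F^{p,q}=\chi(S,\Omega^p_S\otimes E).
\]
Only one term of this sum has not yet been bounded. We conclude that
\begin{equation}\label{middim}
\dim F^{p,d-p}\leq C(n)\chi .
\end{equation}
As $\Box=2\Delta''$ in degree $d$, this proves the statement for $S$. When $d=0$ the sum has a single term, and no induction hypothesis is needed.

\emph{Slices of dimension $l>d$.} Let $Y$ be such a slice. By the Lefschetz decomposition and the induction hypothesis, it is enough to consider primitive forms of a fixed type $(p,q)$ with $p+q=d$. Let $\alpha_1,\dots,\alpha_N$ be orthonormal eigenforms of this kind, with eigenvalues $\leq\tau_d$. Then $a_Y=N$ and $b_Y\leq\tau_dN$. The Hodge-Riemann relations give $G_Y=\zeta I$, where $|\zeta|=(l-d)!\geq1$.

Apply Lemma \ref{cut} $l-d$ times, arriving at a slice $S$ of dimension $d$. On each slice along the way we have $a\leq C(n,B)N$ and $b\leq C(n,B)\tau_dN$. By Lemma \ref{middle} and \eqref{middim}, there is a matrix $G''$ of rank at most $C(n)\chi$ with
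\[
\|\zeta I-G''\|_1\leq C(n,B)\sqrt{\tau_d/\sigma}\;N .
\]
Choose $\tau_d$ so that the right hand side is at most $N/2$. The matrix $\zeta I-G''$ acts as $\zeta$ on the kernel of $G''$, so the left hand side is at least $N-\operatorname{rank}G''$. Hence $N\leq2C(n)\chi$, and the induction is complete. \hfill$\square$

\medskip
\noindent\textbf{Proof of Lemma \ref{eigen}.}
The lower bound on $\lambda_1$ is contained in Lemma \ref{weitz}.

Using $T^{1,0}M\cong\Omega^{n-1}_M\otimes K_M^{-1}$, regard $\psi$ as an $(n-1,1)$-form with values in $K_M^{-1}$. Multiply the metric that $g(t)$ induces on $K_M^{-1}$ by $e^{-u}$, so that its curvature becomes $\omega(t)$. This changes norms by bounded factors, and it changes $\db^*$ by a zeroth order term bounded by $C|\nabla u|$. Since $\Box=2\Delta''$ in degree $n$, Lemma \ref{weitz} gives
\[
(\Box\eta,\eta)+(\Box\psi,\psi)\leq C\big(\E(h)+C\|h\|^2\big).
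\]
Also $\|\eta\|^2+\|\psi\|^2$ is comparable to $\|h\|^2$. Here all constants depend only on $n$ and $A$.

By the min-max principle, it suffices to count the eigenvalues $\leq C'(1+\Lambda)$ of $\Box$ on forms with values in $E=\mathcal O_M$ and in $E=K_M^{-1}$, for some $C'=C'(n,A)\geq1$.

Take $k_0$ and $B\geq1$ from Lemma \ref{sections}, and $\tau=\tau(n,B)$ from Lemma \ref{lefschetz}. Let $k$ be the least multiple of $k_0$ with $k\tau\geq C'(1+\Lambda)$. Pass to the K\"ahler form $k\omega(t)$ and the line bundle $L=K_M^{-k}$. Then \eqref{B} holds, and $m\in\{0,1/k\}$ is at most $\tau$. The rescaling divides $\Box$ by $k$. So Lemma \ref{lefschetz} bounds the number of eigenvalues in question by $C(n)\chi$.

A slice $Y$ of codimension $j$ has class $(kc_1(M))^j$, and $TY=TM|_Y-L^{\oplus j}|_Y$ in K-theory. By the Hirzebruch-Riemann-Roch theorem, $\chi(Y,\Omega_Y^p\otimes E)$ is a polynomial in $k$ of degree at most $n$, whose coefficients are universal combinations of the Chern numbers of $M$. By (F4),
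\[
\chi\leq C(n)k^n\leq C(n,A)(1+\Lambda)^n .
\]
This proves the lemma. \hfill$\square$

\section{Proof of the main theorems}
\textbf{Proof of Theorem \ref{main}.}
The estimate \eqref{weyl} and the bound on the rank of $P_t$ follow from (F1), Lemma \ref{eigen} and the observation after it.

(i) By the computation leading to \eqref{pointwise}, two solutions of the linearization of \eqref{RD} satisfy
\[
\frac d{dt}(h,h')=-(\Delta_Eh,h')+\frac12\int\Delta u\,\langle h,h'\rangle .
\]
Consider $j$ solutions. The trace of $\E$ on any $j$-dimensional space is at least $\lambda_1+\cdots+\lambda_j$. So, as long as their Gram determinant is positive, its logarithmic derivative is at most $Cj-c\,j^{1+1/n}$. This bounds the norm of the $j$-th exterior power of the solution operator, which is the product of its first $j$ singular values. The smallest of these is at most their geometric mean, and (i) follows.

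(ii) Fix $\delta\leq\delta_0$. Let $[0,t_*)$ be the maximal interval on which $h$ exists and $K\|h\|_{C^0}\leq\delta$. By Lemma \ref{weitz} and \eqref{energy}, on this interval
\[
\frac d{dt}\|h\|^2\leq\Big(2+C\big(\|\nabla u\|^2_{C^0}+\|\Delta u\|_{C^0}+\delta\big)\Big)\|h\|^2 .
\]
Together with the $C^0$ bounds of Lemma \ref{stability} and with Lemma \ref{curv}, this gives
\begin{equation}\label{growth}
K(t)\|h(t)\|_{C^0}\leq C_2\,\epsilon\,e^{\kappa t}\qquad\text{on }[0,t_*)
\end{equation}
for some $\kappa$. If the K-energy is bounded below, then $\nabla u$ and $\Delta u$ tend to zero and $K(t)=e^{o(t)}$. In that case \eqref{growth} holds for any given $\kappa>1$, once $\delta$ is small enough.

Define $t_\epsilon$ by $C_2\epsilon e^{\kappa t_\epsilon}=\delta/2$. If $t_\epsilon\geq0$, then \eqref{growth} and the extension statement of Lemma \ref{stability} show that $t_*>t_\epsilon$. This proves the first assertion.

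Let $\hat g(s)$ solve $\p_s\hat g=-2Ric(\hat g)$ with $\hat g(0)=g'$. It is isometric to $e^{-t}(g(t)+h(t))$, where $e^{-t}=1-2s$. Note that $T(g(0))=\frac12$. Let $s_\epsilon$ correspond to $t_\epsilon$, and put $r=1-2s_\epsilon$, which is a constant multiple of $\epsilon^{1/\kappa}$. We have just shown that $T(g')\geq\frac12-\frac r2$.

For the upper bound we use Perelman's functionals $\mu(\cdot,\tau)$ and $\lambda_P$ \cite{Pe}, where
\[
\lambda_P=\inf_{\|w\|=1}\int4|\nabla w|^2+Rw^2.
\]
For small $\epsilon$ we have $t_\epsilon\geq1$, and the interior estimates bound $h(1)$ in $C^2$ independently of $g'$. So $\mu(\hat g,\tau)\geq-C$ for $\tau\leq2$ at the time corresponding to $t=1$. By monotonicity, $\mu(\hat g(s_\epsilon),\tau)\geq-C$ for $\tau\leq1$. Test this with the minimizer $w$ for $\lambda_P$, and use Jensen's inequality $-\int w^2\log w^2\leq\log\Vol$. Since $\Vol(\hat g(s_\epsilon))\leq Cr^n$, we get
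\[
-C\leq\tau\,\lambda_P(\hat g(s_\epsilon))+n\log(r/\tau).
\]
Taking $\tau=C_3r$ with $C_3$ large gives $\lambda_P(\hat g(s_\epsilon))\geq1/(C_3r)$. In real dimension $2n$, Perelman's inequality reads $d\lambda_P/ds\geq\lambda_P^2/n$. Hence $T(g')\leq s_\epsilon+nC_3r$, and (ii) is proved.

(iii) Let $[0,t_*)\subset[0,t_1)$ be the maximal interval on which $K\|h\|_{C^0}\leq\delta_0$. By the definition of $P_t$ and the lower bound on $\lambda_1$,
\[
\E(h)\geq8\Lambda\big(\|h\|^2-\|P_th\|^2\big)-C\|P_th\|^2.
\]
So for large $\Lambda$, inequality \eqref{energy} gives
\[
\frac d{dt}\|h\|^2\leq-3\Lambda\|h\|^2+5\Lambda\|P_th\|^2\leq-3\Lambda\|h\|^2+5\Lambda\epsilon^2e^{-2\Lambda t}.
\]
Thus $\|h(t)\|^2\leq(\|h(0)\|^2+5\epsilon^2)e^{-2\Lambda t}$. By Lemmas \ref{stability} and \ref{curv},
\[
K(t)\|h(t)\|_{C^0}\leq C(\Lambda)\,\epsilon\,e^{-(\Lambda-C)t}\qquad\text{on }[0,t_*),
\]
where the constant $C$ in the exponent is independent of $\Lambda$. For $\epsilon\leq\epsilon(\Lambda)$ the right hand side is at most $\delta_0/2$. So $t_*=t_1$, and Lemma \ref{stability} extends the solution if $t_1$ is finite. If $t_1=\infty$, then $\|h(t)\|_{C^0}\to0$ while the diameter of $g(t)$ stays bounded. So the Gromov-Hausdorff distance between the two flows tends to zero. \hfill$\square$

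\medskip
\noindent\textbf{Proof of Theorem \ref{soliton}.}
For a soliton we may take $f=u$. With $\tilde h=e^{-f/2}h$, integration by parts gives
\begin{equation}\label{conj}
\int\langle Hh,h\rangle e^{-f}=\E(\tilde h)+\int\big(\tfrac14|\nabla f|^2-\tfrac12\Delta f\big)|\tilde h|^2 .
\end{equation}
The flow generated by the soliton consists of mutually isometric metrics, and it is $A(n)$-bounded by (F2). So the first assertion follows from Lemma \ref{eigen}, \eqref{conj} and the min-max principle.

Now let $\mathcal R$ be the regular part of a limit of \eqref{KRF}. By \cite{CW}, along a sequence $t_i\to\infty$ the metrics converge smoothly on compact subsets of $\mathcal R$, after pulling back by embeddings, and the Ricci potentials converge to the soliton potential. So $|\nabla f|$ and $|\Delta f|$ are at most $A$. The identity \eqref{conj} holds for tensors with compact support in $\mathcal R$.

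Let $W$ be a finite dimensional space of such tensors on which the Rayleigh quotient of $H$ is at most $\Lambda$. For large $i$, transplant $e^{-f/2}W$ to $(M,g(t_i))$. The Rayleigh quotient of $\Delta_E$ on the transplanted space is at most $\Lambda+C$. By Lemma \ref{eigen}, $\dim W\leq C(1+\Lambda)^n$. The same transplantation shows that $H$ is bounded below. The min-max principle for the Friedrichs extension completes the proof. \hfill$\square$

\begin{rmk}
Theorem \ref{main} is not a stable manifold theorem. Part (iii) reduces the convergence of a nearby Ricci flow to the decay of boundedly many modes. When the limit is singular, we have not shown that this decay can be arranged by finitely many conditions on the initial metric. The natural approach would require an exponential dichotomy for the linearized flow, and therefore gaps in the spectrum of the weighted Einstein operator that persist as $t\to\infty$. The bound \eqref{weyl} provides gaps at each time, but we have not proved that they persist.
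\end{rmk}

\end{document}
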